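\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\def\R{\mathbb R}
\def\Om{\Omega}
\def\om{\omega}
\def\e{\varepsilon}
\def\pa{\partial}
\def\ov{\overline}
\def\Id{{\rm Id}}
\def\Div{{\rm div}}
\def\dist{{\rm dist}}
\def\diam{{\rm diam}}
\def\INT{{\rm int}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stagnation points of steady Euler flows]{Uniqueness of the stagnation point for steady Euler flows in convex domains and applications to isovortical rearrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth steady Euler flow with positive vorticity in a smooth bounded convex planar domain has exactly one stagnation point. The same holds for nonnegative vorticity if the velocity has no zero of infinite order. We assume no stability, no symmetry, and no semilinear equation for the stream function. As a consequence, a positive vorticity with a saddle point has no smooth steady rearrangement in any such domain.\\
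\textbf{MSC 2020:} 35Q31, 35B38, 76B03, 53A10.\\
\textbf{Keywords:} steady Euler flow, stagnation point, convex domain, L\'opez--Ros deformation, mean convex surface.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Steady flows and semilinear equations}
Let $\Om\subset\R^2$ be a bounded simply connected domain with smooth boundary. A {\it steady Euler flow} in $\Om$ is a solution of
\begin{equation}\label{euler}
(v\cdot\nabla)v=-\nabla p\,,\qquad \Div\,v=0\qquad\mbox{in $\Om$}\,,
\end{equation}
with $v$ tangent to $\pa\Om$. It has the form $v=(\pa_2u,-\pa_1u)$, where the {\it stream function} $u$ vanishes on $\pa\Om$. The {\it vorticity} $\om=-\Delta u$ is constant along streamlines, and the {\it stagnation points} are the critical points of $u$. Every solution of
\begin{equation}\label{semilinear}
-\Delta u=f(u)\quad\mbox{in $\Om$}\,,\qquad u=0\quad\mbox{on $\pa\Om$}\,,
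\end{equation}
defines a steady flow. Conversely, analytic steady flows are either radial or solutions of \eqref{semilinear} \cite{EHSX}. Smooth ones need not be, because different eddies can carry different vorticity profiles \cite{EH}.

A long-standing question, already for \eqref{semilinear}, is whether the convexity of $\Om$ forces the critical point to be unique. Cabr\'e and Chanillo \cite{CC} proved this for semi-stable solutions when $\pa\Om$ has positive curvature, and De Regibus, Grossi and Mukherjee \cite{DGM} allowed the curvature to vanish. Nadirashvili \cite{N} obtained the corresponding result for Arnold stable flows. Without stability, the known results rely on symmetry \cite{GNN,GPSY} or on the concentration of the vorticity at points \cite{GT,WZu}, or they concern a particular nonlinearity, as in the recent uniqueness theorems for the Lane--Emden equation \cite{BCDT,CLPZZ}. In several rigidity theorems for \eqref{euler} the uniqueness of the stagnation point is a hypothesis \cite{HN,WZh}.

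\subsection{Flows in a convex container}
Our main result is that the sign of the vorticity suffices, and that one does not need \eqref{semilinear}.

\begin{theorem}[Uniqueness of the stagnation point]\label{mainthm}
Let $\Om\subset\R^2$ be a bounded convex domain with smooth boundary, and let $v\in C^\infty(\ov\Om;\R^2)$ be a steady Euler flow with $\om\ge0$. If $v$ has no zero of infinite order, then $v$ has exactly one stagnation point in $\ov\Om$. In particular, this is the case whenever $\om>0$ in $\Om$.
\end{theorem}

The streamlines are therefore nested closed curves, and \eqref{semilinear} holds a posteriori with a continuous $f$.

\begin{remark}
None of the three hypotheses can be dropped. The flow with constant vorticity can have arbitrarily many stagnation points in domains which are almost convex \cite{GG}. A second Dirichlet eigenfunction of the disc gives a steady flow with two eddies and sign-changing vorticity. A radial vorticity $\om\ge0$ which vanishes near the center of a disc gives a flow with a stagnant core.
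\end{remark}

\subsection{Isovortical rearrangements}
Since the Euler equations transport the vorticity, one looks for steady flows among the rearrangements of a given function by area-preserving diffeomorphisms. The problem of deciding which of these classes contain a smooth steady flow goes back to Arnold. Choffrut and \v{S}ver\'ak \cite{CS} solved it near nondegenerate flows without stagnation points in an annulus. Ginzburg and Khesin \cite{GK} found topological obstructions, and Izosimov and Khesin \cite{IK} characterized the Morse classes which contain a steady flow for {\it some} Riemannian metric. These obstructions do not depend on the metric, and they do not exclude the simplest case beyond a single vortex, a positive vorticity with two maxima and a saddle. For the Euclidean metric on a convex domain we obtain the following answer.

\begin{theorem}\label{thm:orbit}
Let $\Om$ be as in Theorem \ref{mainthm}, and let $\om_0\in C^\infty(\ov\Om)$ be positive in $\Om$. Assume that $\om_0$ has in $\Om$ either a nondegenerate saddle point or two isolated critical points. Then there is no diffeomorphism $\phi$ of $\ov\Om$ such that $\om_0\circ\phi$ is the vorticity of a smooth steady Euler flow.
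\end{theorem}

\subsection{A deformation of the graph}
The momentum flux $v\otimes v+p\,\Id$ is divergence free, so it has a potential $\Psi_0:\ov\Om\to\R^2$. Potentials of this kind are classical, see \cite{B}. We study the surfaces
\[
X_E(x)=\big(\Psi_0(x)-Ex,\;u(x)\big)\in\R^3\,,\qquad E\in\R\,.
\]
When $E$ is very negative, $X_E$ is a graph and bounds a solid. We increase $E$ and show that $X_E$ continues to bound an immersed solid. The reason is that two sheets which are about to touch from the inside must come from the same streamlines. They share one vorticity profile, and after one change of the height variable they are both mean convex. On the other hand, at an extra stagnation point the solid has a neck, which pinches when $E$ reaches a critical value $E_0$. This scheme is modeled on the deformation of minimal surfaces of L\'opez and Ros \cite{LR}, in the form used by Ros \cite{R} for surfaces with convex planar boundaries.

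The main difficulty is that $X_E$ may cease to be an immersion near $\pa\Om$ long before $E$ reaches $E_0$. We then have to cut the solid at a streamline which need not be convex, and show that its new base does not pinch. We do this with a generating family built from the discarded part of the flow. This is where the convexity of $\Om$ is used in an essential way.

\subsection{Organization of the paper}
Section \ref{sec:hyp} fixes the notation. Section \ref{sec:fill} treats the solid bounded by $X_E$, and Section \ref{sec:label} treats its base. Theorems \ref{mainthm} and \ref{thm:orbit} are proved in Sections \ref{sec:proof} and \ref{sec:orbit}.

\section{Hypotheses and Notation}\label{sec:hyp}
We assume throughout that:

\smallskip
\noindent{\bf (h1):} $\Om$ is bounded and convex, and $\pa\Om$ is smooth with curvature $\kappa\ge0$.

\smallskip
\noindent{\bf (h2):} $u\in C^\infty(\ov\Om)$ is the stream function of a steady Euler flow, and $\om=-\Delta u\ge0$.

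\smallskip
\noindent{\bf (h3):} $\nabla u$ has no zero of infinite order in $\Om$.

\smallskip
By the strong minimum principle and Hopf's lemma, $u$ is positive in $\Om$, has no local minimum there, and has no critical point on $\pa\Om$. We set
\[
q=|\nabla u|\,,\qquad P=-p\,,\qquad F=P-\frac{q^2}2\,.
\]
Where $q>0$ we write $n=-\nabla u/q=(\cos\theta,\sin\theta)$ and $\tau=(-\sin\theta,\cos\theta)$. The equations \eqref{euler} read $P_1=u_2u_{12}-u_1u_{22}$ and $P_2=u_1u_{12}-u_2u_{11}$. Hence
\begin{equation}\label{system}
\nabla F=\om\,\nabla u\,,\qquad q^2\,\nabla\theta=(P_2,-P_1)\,,\qquad \Div(q^{-2}\nabla P)=0\,,
\end{equation}
the last two identities holding where $q>0$. We normalize $p$ so that $F=0$ on $\pa\Om$.

The same equations say that the rows of $P\,\Id-\nabla u\otimes\nabla u$ are curl free. Thus this matrix is the differential of a smooth map $\Psi_0:\ov\Om\to\R^2$. The maps $\Psi_E=\Psi_0-Ex$ satisfy
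\begin{equation}\label{DPsi}
D\Psi_E\,\tau=(P-E)\,\tau\,,\qquad D\Psi_E\,n=(P-E-q^2)\,n\,,\qquad \Delta\Psi_E=2\om\,\nabla u\,.
\end{equation}

Let $h>0$ be the lowest critical value of $u$, and set
\[
A=\{x\in\ov\Om:u<h\}\,,\qquad \Gamma_t=\{u=t\}\,,\qquad D_t=\{u\ge t\}\,.
\]
The gradient flow of $u$ identifies $A$ with $\pa\Om\times[0,h)$. For $t<h$, the set $D_t$ is therefore a smooth closed disc bounded by $\Gamma_t$, and $D_h=\bigcap_{t<h}D_t$ is connected. Since $u$ has no local minimum, $\Gamma_h\subset\ov A$.

On $A$ the function $F$ depends only on $u$. We write $F(t)$ for its value on $\Gamma_t$, and we set $f=F'\ge0$ and
\[
E_0=F(h)\ge0\,.
\]
We claim that
\begin{equation}\label{FE0}
P\ge F\ge E_0\qquad\mbox{on $D_h$}\,.
\end{equation}
Indeed, let $G=(E_0-F)_+$ on $D_h$ and $G=0$ on $A$. Then $G$ is Lipschitz, and $\int G\om=\int\nabla G\cdot\nabla u=-\int_{\{G>0\}}\om q^2$. Hence $\om=0$ on $\{G>0\}$, so that $\nabla G=0$ and $G=0$.

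Finally, $\theta$ increases by $2\pi$ along each $\Gamma_t$, so $P$ is not constant on $A$. By \eqref{system}, the strong maximum principle and the Hartman--Wintner theorem \cite{HW},
\begin{equation}\label{Popen}
\mbox{$P$ has no local extremum and only isolated critical points in $A\cap\Om$.}
\end{equation}

\section{Fillings of the deformed graph}\label{sec:fill}

\begin{definition}
A level $t\in[0,h)$ is {\it admissible for $E$} if $P>E$ on $D_t$, and either $t=0$ or $F(t)<E$. In this case we let
\[
N_t=\{(x,z):t\le z\le u(x)\}\,,\qquad \hat x=(x,u(x))\,.
\]
A {\it filling for $(E,t)$} is a smooth map $\pi:N_t\to\R^2$ such that $\det D_x\pi>0$ and $\pi(\hat x)=\Psi_E(x)$ for all $x\in D_t$. Its {\it base} is the immersion $\pi(\cdot,t):D_t\to\R^2$.
\end{definition}

Admissibility is an open condition on $E$. If $\pi$ is a filling, then $\Pi(x,z)=(\pi(x,z),z)$ is an immersion of $N_t$ into $\R^3$, and $\Pi(\hat x)=X_E(x)$. Each map $\pi(\cdot,z)$ preserves the orientation. By \eqref{DPsi}, the outer normal of the immersed solid at $X_E(x)$ is therefore a positive multiple of
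\begin{equation}\label{normal}
\big(-\nabla u,\;P-E-q^2\big)\,.
\end{equation}

We say that a family of fillings with the same level $t$ has {\it uniformly thick bases} if for each $r>0$ there is $\delta>0$ with the following property. Whenever $a,b\in\Gamma_t$ are joined by a path in $D_t$ whose image under one of the bases has diameter less than $\delta$, we have $|a-b|<r$. We set $R=1+\max_{\ov\Om}|x|$.

\begin{proposition}\label{prop:continue}
Let $t$ be admissible for $E$, let $E_j\to E$, and let $\pi_j$ be fillings for $(E_j,t)$ with uniformly thick bases. Then there is $s_0>0$ such that, for infinitely many $j$, there is a smooth $\xi_j:N_t\to\R^2$ with $|\xi_j|\le R$ for which $\pi_j-s\,\xi_j$ is a filling for $(E_j+s,t)$ whenever $0\le s\le s_0$.
\end{proposition}

\begin{proof}
For $a,b\in D_t$, let $d_j(a,b)$ be the infimum of $\diam\,\Pi_j(\sigma)$ over the paths $\sigma$ in $N_t$ from $\hat a$ to $\hat b$. These are pseudometrics with $d_j(a,b)\le C|a-b|$. Up to a subsequence, they converge uniformly to a pseudometric $d$, and $d(a,b)\ge|X_E(a)-X_E(b)|$. Since $X_E$ is an immersion of $D_t$, the set
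\[
\mathcal T=\{(a,b):a\ne b\,,\ d(a,b)=0\}
\]
is compact. We first show that it is empty. If it is not, choose $(a,b)\in\mathcal T$ such that $z_0=u(a)=u(b)$ is minimal.

\medskip
\noindent{\it Step one: $z_0>t$.} Suppose that $z_0=t$. If $t=0$, then $d\Psi_E=(P-E)\tau\,ds$ on $\pa\Om$ with $P>E$. So $\Psi_E$ embeds $\pa\Om$ as a convex curve, which contradicts $\Psi_E(a)=\Psi_E(b)$.

If $t>0$, then $P-E_j<q^2$ near $\Gamma_t$, and Lemma \ref{lem:collar} below applies. Take paths from $\hat a$ to $\hat b$ whose images have diameter tending to zero. The lemma retracts them, without changing $\pi_j$, into the union of the base and the graph over $\{t\le u\le t+o(1)\}$. Pushing the latter onto $\Gamma_t$ along the gradient lines of $u$ changes $\pi_j$ by $o(1)$. The resulting paths contradict the thickness of the bases.

\medskip
\noindent{\it Step two: two sheets touch from the inside.} Let $Y=X_E(a)$. Choose a small open ball $B\subset\{z>t\}$ centered at $Y$, so that the part of $X_E$ in $B$ consists of finitely many embedded discs through $Y$, each transversal to $\pa B$ and dividing $B$ in two. For large $j$, the part of $X_{E_j}$ in $B$ consists of nearby discs.

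Let $G_j$ be the component of $\Pi_j^{-1}(B)$ which contains $\hat a$ and $\hat b$. Its boundary consists of some of these discs, and we may assume that the selection does not depend on $j$. Attach to $G_j$, along each boundary disc, the part of $B$ on the outer side of that disc. We obtain a connected manifold with a proper local homeomorphism onto $B$. This map is a covering, hence a homeomorphism. Thus the outer parts are pairwise disjoint, and $\Pi_j$ maps $G_j$ homeomorphically onto their complement in $B$.

In the limit all the discs pass through $Y$, and their open outer tangent half-spaces are pairwise disjoint. Hence there are exactly two discs, those through $a$ and $b$, and their outer normals at $Y$ are opposite. At a critical point of $u$ the vector \eqref{normal} points straight up. It follows that $q(a),q(b)>0$, that $n(b)=-n(a)$, and that
\begin{equation}\label{opposite}
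\frac{F(a)-E}{q(a)}+\frac{F(b)-E}{q(b)}=\frac{q(a)+q(b)}2\,.
\end{equation}

\medskip
\noindent{\it Step three: both sheets are mean convex.} Near $Y$ the two discs are graphs over a vertical plane, and $\Pi_j(G_j)$ is the region between them. The horizontal segments across this region lift to $N_t$. So, for each $z$ near $z_0$, there are points of $\Gamma_z$ near $a$ and near $b$ which lie in the same component of $D_z$. When $z$ is a regular value, this component has connected boundary because $u$ has no local minimum, and $F$ is constant on that boundary. By Sard's theorem and continuity, $F$ is the {\it same} smooth function $\tilde F(u)$ near $a$ and near $b$. By \eqref{opposite}, $2(\tilde F(z_0)-E)=q(a)q(b)>0$.

Set $w=\sqrt{2(\tilde F-E)}$, and replace the height $z$ by $\zeta(z)$, where $\zeta'=w$. We have $ww'=\om$ and $P-E=(q^2+w^2)/2$. By \eqref{DPsi}, the map $\tilde X=(\Psi_E,\zeta(u))$ is conformal near $a$ and near $b$, and
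\[
\Delta\tilde X=\frac{\om}{w}\,\big(2w\nabla u,\;q^2-w^2\big)\,.
\]
The vector in parentheses is normal to $\tilde X$, and by \eqref{normal} it points to the inner side. Since $\om\ge0$, both sheets are mean convex. They are ordered, they touch at a point, and each lies on the inner side of the other. By the strong maximum principle they coincide near that point.

The horizontal segments slightly below $Y$ therefore have length tending to zero. This gives a pair in $\mathcal T$ below the level $z_0$, a contradiction. Hence $\mathcal T=\emptyset$.

\medskip
\noindent{\it Step four: construction of $\xi_j$.} There is $r>0$ such that, for each $a\in D_t$ and large $j$, some smooth $\lambda_a:\R^3\to\R^2$ satisfies $|\lambda_a|\le R$, $|D\lambda_a|\le C$, and $\lambda_a\circ X_{E_j}={\rm id}$ on $B_r(a)\cap D_t$. Since $\mathcal T=\emptyset$, there is $\delta>0$ such that $d_j(a,b)\le2\delta$ implies $|a-b|<r$ for large $j$.

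Choose finitely many points $a_i$, independent of $j$, such that each $x\in D_t$ has $d_j(x,a_i)<\delta/2$ for some $i$. Fix a cutoff $\chi\in C_c^\infty(B_\delta;[0,1])$ in $\R^3$ which equals $1$ on $B_{\delta/2}$. Let $\chi_i=\chi(\Pi_j-X_{E_j}(a_i))$ on the component of $\Pi_j^{-1}(B_\delta(X_{E_j}(a_i)))$ which contains $\hat a_i$, and let $\chi_i=0$ elsewhere. Take a smooth function $\Theta(s)\ge\max\{s,1/2\}$ with $\Theta(s)=s$ for $s\ge1$, and set
\[
\xi_j=\frac{\sum_i\chi_i\;\lambda_{a_i}\circ\Pi_j}{\Theta\big(\sum_i\chi_i\big)}\,.
\]
If $\chi_i(\hat x)>0$, then $d_j(x,a_i)\le2\delta$. Hence $\xi_j(\hat x)=x$, and $\pi_j-s\xi_j$ has the boundary values $\Psi_{E_j+s}$. Locally $\xi_j$ is a function of $\Pi_j$ with a Lipschitz constant $L$ independent of $j$. Therefore $D_x(\pi_j-s\xi_j)$ is invertible for $0\le s<1/L$, and the proposition follows.
\end{proof}

\subsection{A supporting lemma}

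\begin{lemma}\label{lem:collar}
Let $\pi$ be a filling for $(E,t)$, let $t\le t_1<t_2<h$, and assume that $P-E<q^2$ on $\{t_1\le u\le t_2\}$. Then there is a retraction of $N_t\cap\{t_1\le z\le t_2\}$ onto
\[
W=\big(D_{t_1}\times\{t_1\}\big)\cup\{\hat x:t_1\le u(x)\le t_2\}
\]
which preserves $\pi$, does not increase $z$, and maps $D_{t_2}\times\{t_2\}$ homeomorphically onto $W$.
\end{lemma}

\begin{proof}
Pull back the upward unit vector field of $\R^3$ by $\Pi$. By \eqref{normal}, it points strictly into $N_t\cap\{t_1\le z\le t_2\}$ along both parts of $W$. Each trajectory thus runs from a point of $W$ to a point of $D_{t_2}\times\{t_2\}$, and $\pi$ is constant on it. We send each trajectory to its initial point.
\end{proof}

\section{Labellings of the base}\label{sec:label}
Let $t>0$ be admissible for $E$. On $\{0\le u\le t\}$ we define
\[
k=\sqrt{2(E-F)}\,,\qquad \gamma(x)=\int_{u(x)}^t\sqrt{2(E-F(s))}\,ds\,.
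\]
Since $P-E=(q^2-k^2)/2$, it follows from \eqref{DPsi} that
\begin{equation}\label{lorentz}
|D\Psi_E\,\xi|^2-(\nabla\gamma\cdot\xi)^2=(P-E)^2|\xi|^2\qquad\forall\xi\in\R^2\,.
\end{equation}
Given $\e\in(0,1)$, we extend $\Psi_E$ and $\gamma$ to $\mathcal M=\R^2\setminus\INT D_t$ by
\[
\Psi_E(x+sn)=\Psi_E(x)-sn\,,\qquad \gamma(x+sn)=\gamma(x)+(1-\e)s\,,\qquad x\in\pa\Om\,,\ s\ge0\,.
\]
For $y\in\R^2$ we consider the bounded open set
\[
U_y=\{x\in\mathcal M:|y-\Psi_E(x)|<\gamma(x)\}\,.
\]

\begin{definition}
Let $\pi$ be a filling for $(E,t)$ with $t>0$, and denote its base again by $\pi$. A {\it labelling} assigns to each $p\in\INT D_t$ a component $V(p)$ of $U_{\pi(p)}$, in such a way that:
\begin{itemize}
\item[(a)] if $x\in V(p)$, then $x\in V(p')$ for all $p'$ near $p$;
\item[(b)] $V(p)$ shrinks to $a$ as $p\to a\in\Gamma_t$.
\end{itemize}
A filling is {\it labelled} if $t=0$, or if it has a labelling for some $\e$.
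\end{definition}

From now on the letter $p$ denotes a point of the base. It is enough to check (a) for one point of each $V(p)$. We use (a) through the following {\it barrier property}. Let $O\subset\mathcal M$, and suppose that $U_{\pi(p)}$ misses the relative boundary of $O$ for all $p$ on a path in $\INT D_t$. If $V(p)\subset O$ at one point of the path, then the same holds along the whole path.

\begin{proposition}\label{prop:label}
Let $t$ be admissible for every $E$ in a compact interval $I$.
\begin{itemize}
\item[(i)] The labelled fillings for $(E,t)$, $E\in I$, have uniformly thick bases.
\item[(ii)] If $\pi$ is a labelled filling for $(E,t)$ and $t'>t$ is admissible for $E$, then the restriction of $\pi$ to $N_{t'}$ is labelled.
\item[(iii)] If $\{\pi_E\}_{E\in I}$ is a piecewise affine path of fillings whose first element is labelled, then all its elements are labelled.
\end{itemize}
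\end{proposition}

\begin{proof}
We use Lemmas \ref{lem:local} and \ref{lem:singular} below. Decreasing $\e$ enlarges the sets $U_y$. By Lemma \ref{lem:local}, passing to the larger components turns a labelling into a labelling. We may therefore take $\e$ as small as we wish.

\medskip
\noindent{\it Step one: proof of {\rm (i)}.} For $t=0$ this holds because $\Psi_E$ embeds $\pa\Om$. Let $t>0$, and let $r,\rho$ be as in Lemma \ref{lem:local}. Consider a path from $a$ to $b$ whose image has diameter less than $\rho$. We may assume that it meets $\Gamma_t$ only at its ends. Its labels start in $B_r(a)$, and they stay there by the barrier property. They shrink to $b$ at the other end, so $|a-b|\le r/2$.

\medskip
\noindent{\it Step two: proof of {\rm (ii)}.} By Lemma \ref{lem:collar}, the new base is identified with the old base together with the collar $\{t\le u\le t'\}$, which is mapped to the plane by $\Psi_E$. We label a point $x$ of the collar with $u(x)<t'$ by the component of $U_{\Psi_E(x)}$ which contains $x$. This gives (b), by Lemma \ref{lem:local}.

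If $t>0$, the sets $U_y$ grow when $t$ is replaced by $t'$. We label a point $p$ of the old base by the component which contains $V(p)$. Property (b) of the old labelling gives (a) along $\Gamma_t$.

If $t=0$, the old base is an immersed disc with embedded convex boundary. It is thus a diffeomorphism onto a convex set $K$, whose outer normal at $\Psi_E(x)$ is $n(x)$. For $y\in K$ and $x\in\pa\Om$ we have
\[
|y-\Psi_E(x+Sn)|\le\sqrt{S^2+(\diam K)^2}<\gamma(x)+(1-\e)S\,,
\]
if we choose first $S$ large and then $\e$ small. So $U_y$ contains the curve $\{x+Sn:x\in\pa\Om\}$, and we label $y\in K$ by the component containing this curve. For $y=\Psi_E(x)$ with $x\in\pa\Om$, the segment from $x$ to $x+Sn$ lies in $U_y$. Hence the two definitions agree along $\Gamma_0$.

\medskip
\noindent{\it Step three: two estimates.} We turn to (iii), with $t>0$. After subdividing $I$, we may assume that $\pi_E$ is affine in $E$, and that Lemma \ref{lem:singular} holds on $I$ with fixed $y_0$, $m$ and $\e$. Let $\ell(p)=\dist(p,\Gamma_t)$, and fix $r,\rho$ as in Lemma \ref{lem:local}.

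Take $\delta>0$ small, and let $p$ satisfy $0<\ell(p)\le4\delta$, with nearest point $a\in\Gamma_t$. The base preserves the orientation, while $\Psi_E$ reverses it near $\Gamma_t$. Hence $\pi_E(p)\in\Psi_E(B_r(a)\cap\{u<t\})$, and $U_{\pi_E(p)}\cap B_r(a)$ is a nonempty component of $U_{\pi_E(p)}$. We call it the {\it canonical label} of $p$. By (b) and the barrier property, every labelling is canonical on $\{\ell\le4\delta\}$.

Next, there is $\eta>0$ such that, for every labelling and every $E\in I$,
\begin{equation}\label{deep}
\gamma\ge2\eta\quad\mbox{on $V(p)$}\qquad\mbox{whenever $\ell(p)\ge\delta$}\,.
\end{equation}
Indeed, if $x\in V(p)$ and $\gamma(x)$ is very small, then $x$ is very close to some $a\in\Gamma_t$, and $\pi_E(p)$ is very close to $\Psi_E(a)$. Since $\ell(p)\ge\delta$, a short path in $\INT D_t$ joins $p$ to a point $p'$ with $\pi_E(p')=\Psi_E(a)$. The barrier property gives $V(p')\subset U_{\Psi_E(a)}\cap B_r(a)$. This set is empty by Lemma \ref{lem:local}, a contradiction.

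\medskip
\noindent{\it Step four: transport of the labels.} Let $g(E,y,x)=|y-\Psi_E(x)|-\gamma(x)$. Let $Z$ be the compact set where $g=0$, $\gamma\ge\eta$, $E\in I$, and $y$ lies in a large closed ball containing the images of all the bases. On $Z$ we write $y=\Psi_E(x)+\gamma(x)\,e$ with $|e|=1$. Then $\nabla_yg=e$, and by Lemma \ref{lem:singular} the pair $(x,e)$ is regular wherever $e\cdot(y-y_0)<m$.

Fix $\Lambda$ with $\Lambda m/2>\max_Z|\pa_Eg|$. Near each point of $Z$ with $e\cdot(y-y_0)\le m/2$ there is a direction in $x$ along which $g$ strictly decreases. Combining these directions by a partition of unity, and multiplying by a large constant, we obtain a smooth bounded field $\xi(E,y,x)$ such that
\[
\pa_Eg-\Lambda\,e\cdot(y-y_0)+\xi\cdot\nabla_xg<0\qquad\mbox{on $Z$}\,.
\]
For $x\in\pa\Om$ this holds for both one-sided gradients. Consequently, as long as $\gamma>\eta$ and $y$ stays in the ball, the inequality $g<0$ is preserved for increasing $E$ by the system
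\[
\frac{dy}{dE}=-\Lambda\,(y-y_0)\,,\qquad \frac{dx}{dE}=\xi(E,y,x)\,.
\]
Since the bases are immersions, there is a smooth flow $p\mapsto p(E)$ on $D_t$, stationary near $\Gamma_t$, such that $y=\pi_E(p(E))$ solves the first equation while $\ell(p(E))\ge\delta$.

Suppose that a labelling is given at $E'\in I$, and let $E''>E'$ be close to $E'$. If $\ell(p(E'))\ge2\delta$, we transport $V(p(E'))$ by the second equation. By \eqref{deep}, its image is a connected subset of $U_{y(E'')}$, and we label $p(E'')$ by the component containing it. If $\ell(p(E'))\le3\delta$, we give $p(E'')$ its canonical label. The two definitions agree on the overlap, because the transported points remain in $B_r(a)$. Properties (a) and (b) are inherited. The allowed size of $E''-E'$ depends neither on $E'$ nor on the labelling, so finitely many steps prove (iii).
\end{proof}

\subsection{Supporting lemmas} In these lemmas $t>0$ is admissible for $E$.

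\begin{lemma}\label{lem:local}
For every small $r>0$ there is $\rho>0$, locally uniform in $E$, such that the following holds for $a\in\Gamma_t$ and $|y-\Psi_E(a)|<\rho$. The set $U_y\cap B_r(a)$ is connected, and its points satisfy $|x-a|\le C|y-\Psi_E(a)|\le r/2$. It is nonempty if and only if $y\in\Psi_E(B_r(a)\cap\{u<t\})$.
\end{lemma}

\begin{proof}
Extend $\gamma$ slightly beyond $\Gamma_t$ by the same formula. Since $P>E$ near $a$, \eqref{lorentz} shows that $\Psi_E$ is a local coordinate there, in which $\gamma$ has a Lipschitz constant $L<1$. If $x\in U_y\cap B_r(a)$, it follows that $(1-L)|\Psi_E(x)-\Psi_E(a)|<|y-\Psi_E(a)|$. In this coordinate $|y-\Psi_E|-\gamma$ increases along the rays from $y$. So $U_y\cap B_r(a)$ is star-shaped about $y$, and it is nonempty exactly when $\gamma$ is positive at $y$.
\end{proof}

We now set
\[
S_E=\{x\in\ov\Om:P=E\}\cup\{x\in\pa\Om:P\ge E\}\,,\qquad c_E=\Psi_E+\gamma\,n\,.
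\]
The set $S_E$ is a nonempty compact subset of $\{u<t\}$.

\begin{lemma}\label{lem:convex}
For all $x,x'\in S_E$ we have $n(x)\cdot\big(c_E(x)-c_E(x')\big)\ge0$.
\end{lemma}

\begin{proof}
By \eqref{Popen}, every point of $S_E$ is a limit of points of $S_{E'}$ as $E'\uparrow E$. We may thus assume that $E$ is a regular value of $P$ and of $P|_{\pa\Om}$. Then $\{u\le t,\ P\ge E\}$ is bounded by $\Gamma_t$ and by $S_E$, which is a finite union of closed piecewise smooth curves. We orient these curves so that the region lies on their left.

Along $\{P=E\}$ we have $d\theta=q^{-2}|\nabla P|\,ds>0$ by \eqref{system}, and along $\pa\Om$ we have $d\theta=\kappa\,ds\ge0$. Hence $\theta$ increases by a positive multiple of $2\pi$ along each curve. By Stokes' theorem the total increase equals that along $\Gamma_t$, which is $2\pi$. So $S_E$ is a single curve.

On $\{P=E\}$ we have $k=q$, $d\Psi_E=q\,n\,du$ and $d\gamma=-q\,du$, whence $dc_E=\gamma\,\tau\,d\theta$. On $\pa\Om$ we have $dc_E=(P-E+\gamma\kappa)\,\tau\,ds$. Thus $dc_E=\tau\,d\mu$ for a nonnegative measure $\mu$. Going from $x$ to $x'$ along an arc of $S_E$ on which $\theta$ changes by at most $\pi$, we find that $n(x)\cdot c_E$ does not increase.
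\end{proof}

Let $x\in\mathcal M\setminus\Gamma_t$ and $|e|=1$. We call $(x,e)$ {\it regular} if the function $e\cdot\Psi_E+\gamma$ has positive derivative at $x$ in some direction. For $x\in\pa\Om$ we require this of both one-sided gradients, with the same direction. This is an open condition on $(E,x,e)$.

\begin{lemma}\label{lem:singular}
There are $y_0\in\R^2$ and $m>0$ such that, for all small $\e$ and all $E'$ near $E$, every pair $(x,e)$ which is not regular for $E'$ satisfies
\[
e\cdot(\Psi_{E'}(x)-y_0)+\gamma(x)\ge m\,.
\]
\end{lemma}

\begin{proof}
A level $t'<t$ close to $t$ is also admissible for $E$, and replacing $t$ by $t'$ lowers $\gamma$ by a positive constant $2m$. By Lemma \ref{lem:convex} at the level $t'$, there is $y_0$ such that
\begin{equation}\label{margin}
n\cdot(\Psi_E-y_0)+\gamma\ge2m\qquad\mbox{on $S_E$}\,.
\end{equation}
In the frame $(\tau,n)$, the gradient of $e\cdot\Psi_E+\gamma$ is
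\[
\Big((P-E)\,e\cdot\tau\,,\ kq-\frac{q^2+k^2}2\,e\cdot n\Big)\quad\mbox{in $\Om$}\,,
\]
and at the exterior point $x+sn$, with $x\in\pa\Om$, it is
\[
\Big(\frac{P(x)-E-s\kappa}{1+s\kappa}\,e\cdot\tau\,,\ 1-\e-e\cdot n\Big)\,.
\]
The first vector vanishes only if $P=E$ and $e=n$. The second vanishes only if $e\cdot n=1-\e$ and $P(x)=E+s\kappa\ge E$. In that case $e\cdot\Psi_E+\gamma$ is constant along the ray from $x$.

At a point of $\pa\Om$ the two tangential components agree, so the pair is regular if $(P-E)\,e\cdot\tau\ne0$. If $P\ne E$ and $e=\pm n$, or if $P=E$ and $e\cdot n<1-\e$, then the two normal components have the same strict sign, and the pair is again regular.

In every non-regular case, therefore, the value of $e\cdot\Psi_E+\gamma$ equals its value at a point of $S_E$ where $|e-n|\le\sqrt{2\e}$. The same holds for $E'$, and $S_{E'}$ lies in a small neighborhood of $S_E$. We conclude by \eqref{margin}.
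\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sec:proof}
In Steps one to five we assume that $h<\max u$, and we reach a contradiction. By Hopf's lemma, $\pa\{u>h\}$ contains a point with $q>0$. Near this point $\om$ is a smooth function of $u$, so $f$ is smooth on $[0,h]$. We write $\Psi_*=\Psi_{E_0}$.

\medskip
\noindent{\it Step one: fillings up to $E_0$.} Every $E<E_0$ has an admissible level. If $\{P\le E\}$ is empty, we take $t=0$. Otherwise this set is compact in $A$ by \eqref{FE0}, and $F<E$ on it. We then take $t$ slightly above the maximum of $u$ on this set.

For $E_-$ very negative, $\pi(x,z)=\Psi_{E_-}(x)$ is a filling for $(E_-,0)$. We divide $[E_-,E_0)$ into a locally finite sequence of compact intervals, each of which has a common admissible level. Replacing each level by the largest one used so far, we may assume that the levels do not decrease.

On each interval, a labelled filling at the left endpoint extends to a piecewise affine path of fillings with speed at most $R$. Indeed, the fillings reached by such paths are labelled and have uniformly thick bases, by Proposition \ref{prop:label} (i) and (iii). By Proposition \ref{prop:continue}, the supremum of the parameters reached is the right endpoint, and it is attained. Proposition \ref{prop:label} (ii) allows us to pass to the next interval.

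We obtain labelled fillings $\pi_E$ for $(E,t_E)$, $E_-\le E<E_0$, with $|\pi_E-\pi_{E'}|\le R|E-E'|$ on their common domain. Each $\pi_{E'}$ is uniformly continuous. Therefore
\begin{equation}\label{short}
\diam\,\pi_{E_j}(\sigma_j\times\{t_j\})\to0
\end{equation}
whenever $E_j\uparrow E_0$, $t_j\ge t_{E_j}$, and $\sigma_j\subset D_{t_j}$ are paths which shrink to a point.

\medskip
\noindent{\it Step two: the case $f(h)=0$.} Place the origin at a critical point on $\Gamma_h$. By {\bf(h3)}, $u-h=H+O(|x|^{l+1})$, where $H\ne0$ is a homogeneous polynomial of degree $l\ge2$. Since $H$ is superharmonic, it is negative on an open cone. On $A$ we have $\om=f(u)=O(|u-h|)$, so $\Delta H=0$ on that cone. Hence $H$ is harmonic.

It follows that $q\ge c|x|^{l-1}$ and $F-E_0=O(|x|^{2l-1})$. In particular $P\ge E_0$ near the origin. By \eqref{DPsi}, the leading part of $\Psi_*-\Psi_*(0)$ is homogeneous of degree $2l-1$, and its differential is invertible away from the origin. By Euler's identity, $\Psi_*\ne\Psi_*(0)$ on $\pa B_r$ for all small $r$.

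This applies to every critical point on $\Gamma_h$, and $P>E_0$ at the other points of $\Gamma_h$. So $P\ge E_0$ on $D_{t_0}$ for some $t_0<h$, and in Step one we can keep $t_E\le t_0$. Fix a small $r$ with $\ov B_r\subset\{u>t_0\}$.

Let $t_j\uparrow h$. Take points $a_j,b_j\in\Gamma_{t_j}$ near the origin on the bisectors of two different sectors of $\{H<0\}$. Let $\sigma_j\subset D_{t_j}$ join them through the origin along these bisectors. Choose $E_j\uparrow E_0$ such that $P-E_j<q^2$ on $\{t_0\le u\le t_j\}$.

Lemma \ref{lem:collar} carries $\sigma_j\times\{t_j\}$ to a path in $W$ from $\hat a_j$ to $\hat b_j$, with the same image under $\pi_{E_j}$. The points $a_j$ and $b_j$ lie in different components of $A\cap B_r$. So this path contains a point $\hat x$ with $|x|=r$. Its image then has diameter at least $\min_{\pa B_r}|\Psi_*-\Psi_*(0)|-o(1)$, which contradicts \eqref{short}.

\medskip
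\noindent{\it Step three: limit normals.} Assume from now on that $f(h)>0$, and set
\[
\gamma_*(x)=\int_{u(x)}^h\sqrt{2(E_0-F(s))}\,ds\,,\qquad x\in\ov A\,.
\]
For any $E_j\uparrow E_0$ there are admissible levels $t_j\ge t_{E_j}$ with $F(t_j)\to E_0$. Then $t_j\to h$, and the corresponding functions $\gamma$ differ from $\gamma_*$ by $o(1)$, uniformly on $\{0\le u\le t_j\}$.

Let $x\in\Gamma_h$. We call $\nu$ a {\it limit normal at $x$} if $\nu=\lim n(x_j)$ for some $x_j\to x$ with $P(x_j)<E_0$. We claim that there are $y_0\in\R^2$ and $r_0>0$ such that
\begin{equation}\label{limitnormal}
\nu\cdot(\Psi_*(x)-y_0)\ge r_0\qquad\mbox{for every limit normal $\nu$ at any $x\in\Gamma_h$}\,.
\end{equation}

We may assume that $P<E_0$ somewhere in $A$. We also have $P>E_0$ near a regular point of $\Gamma_h$. By \eqref{Popen}, the set $\{P=E_0\}\cap A\cap\Om$ contains a regular arc. As in Lemma \ref{lem:convex}, $\Psi_*+\gamma_*n$ maps this arc to a strictly convex curve, on which we fix three non-collinear points $y_1,y_2,y_3$. We apply Lemma \ref{lem:convex} with $E=P(x_j)$, to the point $x_j$ and to points of $\{P=E\}$ near the arc. In the limit we get $\nu\cdot(\Psi_*(x)-y_i)\ge0$ for $i=1,2,3$. Then \eqref{limitnormal} holds for any disc $B_{r_0}(y_0)$ inside the triangle $y_1y_2y_3$.

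In particular, $\nu$ and $-\nu$ cannot both be limit normals at the same point.

\medskip
\noindent{\it Step four: one side of the neck has $P>E_0$.} At a critical point on $\Gamma_h$ we have $\Delta u=-f(h)<0$, so the nearby critical points lie on a smooth curve. Let $J$ be a component of the critical set in $\Gamma_h$. It is not a closed curve, since the integral of $\om$ over the enclosed region would vanish. It is not a nondegenerate maximum, since $D_h$ is connected. So either $J$ is a nondegenerate saddle, or we are in the {\it degenerate case}, where $J$ is a point or a smooth compact arc on which $D^2u$ has rank one. On $J$ the map $\Psi_*$ takes a constant value $y_*$.

Choose a smooth curve containing $J$ in its interior, tangent along $J$ to the eigenvector of the larger eigenvalue of $D^2u$. Let $\nu$ be its unit normal. Let $\alpha$ be arclength along it and $\beta$ the signed distance from it, so that $J=[\alpha_1,\alpha_2]\times\{0\}$. Near $J$ we have $u_{\beta\beta}<0$, and on $J$ we have $u_{\alpha\beta}=0$. For each $\alpha$, let $\beta_0(\alpha)$ be the maximum point of $u(\alpha,\cdot)$, and let $h+M(\alpha)$ be the maximum value. As we approach $J$,
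\begin{equation}\label{ridge}
|u_\beta|\simeq|\beta-\beta_0|\,,\qquad u_\alpha=M'(\alpha)+o(|\beta-\beta_0|)\,.
\end{equation}

We claim that $M\ge0$ near $[\alpha_1,\alpha_2]$. This is clear at a nondegenerate saddle. In the degenerate case, $M=M'=M''=0$ on $[\alpha_1,\alpha_2]$. Suppose that $M$ takes negative values arbitrarily close to an endpoint. By the mean value theorem for $\sqrt{-M}$, there are points $\alpha$ tending to that endpoint with $M<0$ and $M'^2=o(|M|)$. Choose $\beta$ on either side of $\beta_0$ with $M'^2\ll(\beta-\beta_0)^2\ll|M|$. At these points $q^2=o(|M|)$ and $F\le E_0-c|M|$, so $P<E_0$. By \eqref{ridge}, both $\nu$ and $-\nu$ are limit normals, which is impossible. This proves the claim.

Since $J$ is a component, there are $\alpha_1'<\alpha_1$ and $\alpha_2'>\alpha_2$, arbitrarily close to $\alpha_1$ and $\alpha_2$, at which $M>0$. In a thin box over $[\alpha_1',\alpha_2']$, the set $A$ consists of two disjoint {\it sides}, $\{\beta>\beta_0\}\cap A$ and $\{\beta<\beta_0\}\cap A$. On them $(\beta-\beta_0)^2\ge cM$. In the degenerate case, $M\ge0$ and $M''\to0$ give $M'^2\le o(1)\,M$. So $n$ tends to $\nu$ on one side, and to $-\nu$ on the other, as we approach $J$.

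We claim that, for a small enough box, there are a side $O$ and a unit vector $e$ such that
\begin{equation}\label{goodside}
P>E_0\qquad\mbox{and}\qquad n\cdot e\ge c>0\qquad\mbox{on $O$}\,.
\end{equation}
By \eqref{Popen}, it is enough to prove $P\ge E_0$ in place of $P>E_0$.

Suppose first that $J$ is a point without limit normals. This includes the nondegenerate saddle, where $D^2P=-\det(D^2u)\,\Id$ is positive. Then either side works, with $e=\pm\nu$.

Suppose next that $J$ is an arc. It contains no straight segment. Otherwise $u$ would have the same Cauchy data on that segment as a one-dimensional solution of $-\Delta u=f(u)$, and would coincide with it nearby by unique continuation. Then $P$ would be constant on an open set, against \eqref{Popen}. Near an interior point of $J$ we have $h-u=\beta^2a$ with $a$ smooth and positive. So $\theta$ is smooth modulo $\pi$ across $J$, and $\theta_\alpha$ is the curvature of $J$. Where this curvature is not zero, \eqref{system} shows that $P-E_0$ changes sign across $J$. Thus one of $\pm\nu$ is a limit normal on a dense subset of $J$.

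The last statement also holds in the remaining case, when $J$ is a point with a limit normal. In both cases we set $e=(y_0-y_*)/|y_0-y_*|$. By \eqref{limitnormal}, $\nu\cdot e$ does not vanish on $J$, and every limit normal at a point of $J$ has negative scalar product with $e$. The side on which $n\cdot e>0$ then satisfies \eqref{goodside}.

\medskip
\noindent{\it Step five: a barrier.} Let $e'$ be $e$ rotated by $\pi/2$, so that $\tau\cdot e'\ge c$ on $O$, and let $\varphi=(\Psi_*-y_*)\cdot e'$. The edge $\ov O\cap\Gamma_h$ is a Lipschitz arc containing $J$, along which $d\Psi_*=(q^2/2)\,\tau\,ds$. Hence $\varphi$ has opposite strict signs at its two endpoints, and on the edge $\varphi$ vanishes only where $\Psi_*=y_*$.

By \eqref{DPsi} and \eqref{goodside}, $\varphi$ is strictly monotone along each arc $O\cap\Gamma_t$. For $t$ near $h$ it vanishes at exactly one point $x(t)$ of this arc, and $x(t)$ is smooth in $t$. Since $D\Psi_*$ is invertible on $O$, the function $(\Psi_*(x(t))-y_*)\cdot e$ is strictly monotone. It tends to zero as $t\to h$, so it never vanishes. We can thus choose $t'<h$ such that
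\begin{equation}\label{nopreimage}
\Psi_*\ne y_*\qquad\mbox{on $O\cap\{u\ge t'\}$}\,,
\end{equation}
and such that $|\Psi_*-y_*|>2\gamma_0$ on the two {\it ends} $\ov O\cap\{u\ge t',\ \alpha=\alpha_i'\}$. Here $2\gamma_0$ denotes the value of $\gamma_*$ on $\Gamma_{t'}$. Let $t''\in(t',h)$ be the level at which $\gamma_*=\gamma_0$.

We claim that $|\Psi_*-y_*|>\gamma_0$ on $O\cap\Gamma_{t''}$. If this fails at $x$, lift the segment from $\Psi_*(x)$ to $y_*$ by $\Psi_*$, starting at $x$. Along the lift $|d\gamma_*|<|d\Psi_*|$, by \eqref{lorentz}. So $\gamma_*$ stays in a compact subset of $(0,2\gamma_0)$, and the lift cannot reach the ends either. The whole segment therefore lifts to $O\cap\{u>t'\}$, which contradicts \eqref{nopreimage}.

Let $O'=O\cap\{u\ge t''\}$, and let $L$ be the union of $O\cap\Gamma_{t''}$ and the two ends. We have shown that $|\Psi_*-y_*|>\gamma_*$ on the compact set $L$. Take $E_j$ and $t_j$ as in Step three. For large $j$ and all $y$ near $y_*$, the set $U_y$ of $(E_j,t_j)$ misses $L$. Hence it misses the relative boundary of $O'\cap\mathcal M$ in $\mathcal M$.

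Let $\sigma_j\subset D_{t_j}$ be the short segment of $\{\alpha=\alpha_1\}$ which crosses $J$ from a point $a_j\in O'\cap\Gamma_{t_j}$ to a point $b_j\in\Gamma_{t_j}$ on the other side. By Proposition \ref{prop:label} (ii), the restriction of $\pi_{E_j}$ to $N_{t_j}$ is labelled. By \eqref{short}, its base maps $\sigma_j$ into a set which shrinks to $y_*$. The labels along $\sigma_j$ start in $O'$, and they remain in $O'$ by the barrier property. But they must shrink to $b_j\notin\ov{O'}$. This contradiction proves that $h=\max u$.

\medskip
\noindent{\it Step six: the maximum is attained at one point.} The stagnation set is now the connected set $\Gamma_h$, on which $P=E_0$. By \eqref{system}, $\pa_nP=-\kappa q^2\le0$ on $\pa\Om$. So \eqref{Popen} and Hopf's lemma give $P<E_0$ on $A$.

Suppose that $\Gamma_h$ is not a point. Let $l\ge2$ be the least vanishing order of $u-h$ on $\Gamma_h$. Near a point where it is attained, $\Gamma_h$ lies in the regular zero set of a derivative of $u$ of order $l-1$. Being connected, $\Gamma_h$ contains a smooth arc of this set. In coordinates $(\alpha,\beta)$ along that arc we have $h-u=\beta^la$, with $l$ even and $a$ smooth and positive. Hence $q^2$ is $\beta^{2l-2}$ times a positive smooth function, and $\theta$ is smooth modulo $\pi$ across the arc.

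Since $P-E_0$ does not change sign, \eqref{system} shows that $\theta$ equals a constant $\theta_0$ on the arc. By \eqref{system} we also have $\Div(q^2\nabla\theta)=0$. If $\theta-\theta_0=\beta^ib(\alpha)+O(\beta^{i+1})$ with $i\ge1$, the leading term of this equation gives $i(i+2l-3)\,b=0$. By induction, $\theta-\theta_0$ vanishes to infinite order on the arc, and so does $E_0-P$.

On the other hand, $E_0-P$ is a positive solution of $\Div(q^{-2}\nabla\,\cdot\,)=0$ for $\beta>0$. On discs of radius $\beta/2$ centered at distance $\beta$ from the arc, the ratio between the largest and smallest values of $q$ is uniformly bounded. Iterating Harnack's inequality gives $E_0-P\ge c\,\beta^C$, a contradiction. Thus $\Gamma_h$ is a single point.

Finally, if $\om>0$ in $\Om$, then $D^2u$ does not vanish in $\Om$, and {\bf(h3)} holds. \qed

\section{Proof of Theorem \ref{thm:orbit}}\label{sec:orbit}
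The hypotheses on $\om_0$ are invariant under diffeomorphisms. It is therefore enough to show that the vorticity $\om>0$ of a smooth steady flow does not satisfy them. By Theorem \ref{mainthm}, the flow has a single stagnation point $x_0$, and $\om=f(u)$ on $A=\ov\Om\setminus\{x_0\}$. Every critical point of $\om$ other than $x_0$ thus lies on a closed streamline of critical points. So only $x_0$ can be an isolated critical point of $\om$. It is not a nondegenerate saddle, because $\om$ is constant on arbitrarily small closed curves around it. \qed

\end{document}
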